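\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\LL}{\mathsf L}
\newcommand{\Pp}{\mathbf P}
\newcommand{\Prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cc}{\mathsf c}
\newcommand{\dd}{\mathsf d}
\newcommand{\tr}{\mathsf t}

\title[Critical Exponent for Biased Random Walk]{Critical Exponent and Near-Critical Crossover for Biased Random Walk on Percolation Clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

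\begin{document}

\begin{abstract}
We consider biased random walk on the infinite cluster of supercritical bond percolation on $\Z^d$, $d\ge3$, when the strength $\lambda$ of the bias is close to the value $\lambda_c$ at which ballistic motion stops. For every supercritical density and every direction of the bias, we prove that the speed is bounded above and below by constant multiples of $\lambda_c-\lambda$ as $\lambda\uparrow\lambda_c$. The transition is therefore continuous, with critical exponent one. We also show that the displacement per unit time at time $t$ is of order $\eta/(t^\eta-1)$ in probability, where $\eta=1-\lambda_c/\lambda$, uniformly in $\lambda$ across the transition. These results establish, up to constant factors, predictions made by Dhar and Stauffer in 1998.
\end{abstract}
\maketitle

\section{Introduction}

Biased random walk on a percolation cluster is a basic model of transport in a disordered medium under an external field. Given a unit vector $\ell\in\R^d$ and a strength $\lambda>0$, the walk crosses an open edge from $x$ to $y$ with probability proportional to $e^{\lambda(y-x)\cdot\ell}$. On the infinite cluster its position $X_t$ satisfies
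\[
\frac{X_t\cdot\ell}{t}\longrightarrow v(\lambda)\qquad\text{almost surely},
\]
for a deterministic speed $v(\lambda)$. Barma and Dhar \cite{BD,Dhar} observed that a strong field holds the walk in dead ends of the cluster, and argued that the speed drops to zero at a finite value $\lambda_c$ of the bias.

The existence of this transition is now well understood. Berger, Gantert and Peres \cite{BGP} in the plane, and Sznitman \cite{Sz} in all dimensions, showed that the speed is positive for weak bias and zero for strong bias. Fribergh and Hammond \cite{FH14} proved that a single threshold $\lambda_c$ separates the two regimes, and that the displacement is $t^{\lambda_c/\lambda+o(1)}$ for $\lambda\ge\lambda_c$. We refer to \cite{BAF} for a survey. These theorems concern a fixed bias, and do not describe the approach to $\lambda_c$. Does the speed tend to zero there, and at what rate? How long must one observe a nearly critical walk before its limiting speed becomes visible?

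Dhar and Stauffer \cite{DS} proposed answers, which they supported by simulations in three dimensions. They predicted that the speed vanishes linearly at the threshold, that the critical velocity at time $t$ decays like $1/\log t$, and that the relaxation time is exponentially large in the inverse distance to the threshold. They combined these predictions in one interpolation formula \cite[(3) and (5)]{DS}. In our parametrization, it says that the velocity at time $t$ is governed by
\begin{equation}\label{eq:Phi}
\Phi_\lambda(t):=\frac{\eta}{t^\eta-1},\qquad \eta:=1-\frac{\lambda_c}{\lambda},
\end{equation}
where $\Phi_{\lambda_c}(t):=1/\log t$.

We prove these predictions, up to constant factors, in every dimension $d\ge3$, for every supercritical density and every direction $\ell$. Theorems~\ref{thm:speed} and~\ref{thm:displacement} state that
\[
v(\lambda)\asymp(\lambda_c-\lambda)_+,
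\qquad
\frac{X_t\cdot\ell}{t}\asymp\Phi_\lambda(t)\quad\text{in probability},
\]
with constants that are uniform for $\lambda$ in compact subsets of $(0,\infty)$. In particular, $\lambda$ may depend on $t$ in the second estimate. The first one includes the identity $v(\lambda_c)=0$, conjectured in \cite{FH14}. For $\lambda<\lambda_c$ we have $\Phi_\lambda(t)/\Phi_\lambda(\infty)=(1-t^{-|\eta|})^{-1}$. Hence the observed velocity is comparable to its limit exactly when $\log t$ is at least of order $(\lambda_c-\lambda)^{-1}$, which is the predicted relaxation time.

Information at and near the critical bias has been available for models with a simpler geometry. Lyons, Pemantle and Peres \cite{LPP} determined the ballistic regime on Galton--Watson trees. For a conditioned percolation model on the ladder, Gantert, Meiners and M\"uller \cite{GMM} studied the regularity of the speed, and L\"ubbers and Meiners \cite{LM} showed that the critical displacement has order $t/\log t$. Gantert and Klenke \cite{GK} computed the speed on random spanning trees of the ladder. In these models a trap hangs from a backbone at a single site. On $\Z^d$ a trap can have many entrances, and its presence affects both the probability that the walk finds it and the routes by which the walk leaves.

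On the percolation side, the closest work is that of Fribergh and Hammond \cite{FH24}, who obtained sharp asymptotics for the probability that a finite supercritical cluster reaches a distant hyperplane when $d\ge3$. Aoun and Khettabi \cite{AK} then proved Ornstein--Zernike asymptotics for finite connections, and a mass gap is established in \cite{FH26}. The purely exponential decay in our Proposition~\ref{prop:shape} is a counterpart of the result of \cite{FH24}. We need it for clusters of a half-space, together with control of the width of their openings, and we give a direct proof. That proof cuts a cluster at a thin layer, and uses a differential inequality in the manner of Aizenman and Newman \cite{AN}.

The main task is to pass from the geometry to the walk without losing any factor that depends on the depth of a trap. Traps of depth $h$ have frequency of order $e^{-2\lambda_ch}$ and hold the walk for a time of order $e^{2\lambda h}$, so that the inverse speed should be comparable to
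\[
\sum_{h\ge0}e^{2(\lambda-\lambda_c)h}\asymp\frac1{\lambda_c-\lambda}.
\]
Even a polynomial error in $h$ would change the exponent. We avoid such errors by treating a trap as a deterministic obstacle inserted into an unconditioned environment. We show that the environment seen by the walk on first reaching a given level is regular on all large scales, uniformly in the level and in the bias. In a regular environment, the probability of finding the obstacle and the resistance of a route around it are controlled by the shape of its opening, whatever its depth.

We do not identify a limit of $v(\lambda)/(\lambda_c-\lambda)$. We also do not treat $d=2$, where long traps are wide \cite{FH14} and Lemma~\ref{lem:surface} fails.

\section{Setup and Statement of the Main Results}

Fix $d\ge3$, a density $p\in(p_c(\Z^d),1)$ and a unit vector $\ell\in\R^d$. Let $\Pp$ be the law of Bernoulli bond percolation $\omega$ with parameter $p$, and let $\mathbf E$ be the corresponding expectation. For $\lambda>0$ and neighbours $x,y\in\Z^d$, put
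\[
\cc(x,y):=e^{\lambda(x+y)\cdot\ell}\,\mathbf 1_{\{\{x,y\}\text{ is open}\}},
\qquad \pi(x):=\sum_y\cc(x,y).
\]
Under $P_x^\omega$, the walk $(X_t)_{t\ge0}$ starts at $x$ and has transition probabilities $\cc(x,y)/\pi(x)$. It does not move from an isolated site. We write $\Prob_\lambda$ for the joint law $\Pp(d\omega)P_0^\omega$, with expectation $\E_\lambda$, and $\Prob^*_\lambda$ for this law conditioned on the origin belonging to the infinite cluster. Define
\[
T_n:=\inf\{t\ge0:X_t\cdot\ell\ge n\}.
\]
By \cite[Theorems 1.2 and 3.4]{Sz}, $\Prob^*_\lambda$-almost surely $X_t\cdot\ell\to\infty$ and $X_t\cdot\ell/t$ converges to a constant $v(\lambda)$. Consequently
\begin{equation}\label{eq:lln}
T_n/n\longrightarrow 1/v(\lambda)\in(0,\infty]\qquad\Prob^*_\lambda\text{-almost surely}.
\end{equation}
By \cite{FH14}, there is $\lambda_c=\lambda_c(d,p,\ell)\in(0,\infty)$ such that $v(\lambda)>0$ for $\lambda<\lambda_c$ and $v(\lambda)=0$ for $\lambda>\lambda_c$.

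Throughout, $I\subset(0,\infty)$ is a compact interval. Positive constants $c,C$ may change from line to line. They may depend on $d,p,\ell$ and $I$, but never on $\lambda\in I$. We write $f\asymp g$ when $cg\le f\le Cg$.

\subsection{Critical Exponent and Crossover for the Velocity}

Our first result identifies the rate at which the speed vanishes.

\begin{theorem}\label{thm:speed}
Let $d\ge3$, $p\in(p_c,1)$ and $|\ell|=1$. There are $c,C>0$ such that
\[
c\,(\lambda_c-\lambda)_+\le v(\lambda)\le C\,(\lambda_c-\lambda)_+
\qquad\text{for all }\lambda\in I.
\]
\end{theorem}

The second describes the walk at finite times, on both sides of the transition.

\begin{theorem}\label{thm:displacement}
Let $d\ge3$, $p\in(p_c,1)$ and $|\ell|=1$, and let $\Phi_\lambda$ be given by \eqref{eq:Phi}. For every $\varepsilon>0$ there are $M,t_0<\infty$ such that
\[
\Prob^*_\lambda\Bigl(M^{-1}\Phi_\lambda(t)\le\frac{X_t\cdot\ell}{t}\le M\,\Phi_\lambda(t)\Bigr)\ge1-\varepsilon
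\qquad\text{for all }\lambda\in I,\ t\ge t_0.
\]
\end{theorem}

\subsection{Near-critical hitting times}

Both theorems are consequences of a uniform estimate for $T_n$. Set
\begin{equation}\label{eq:Psi}
\Psi_\lambda(n):=\frac{1-n^{\lambda/\lambda_c-1}}{\lambda_c-\lambda},
\qquad \Psi_{\lambda_c}(n):=\frac{\log n}{\lambda_c}.
\end{equation}

\begin{theorem}[Uniform order of the hitting times]\label{thm:hitting}
Let $d\ge3$, $p\in(p_c,1)$ and $|\ell|=1$. For every $\varepsilon>0$ there is $M<\infty$ such that
\[
\Prob^*_\lambda\bigl(M^{-1}n\Psi_\lambda(n)\le T_n\le Mn\Psi_\lambda(n)\bigr)\ge1-\varepsilon
\qquad\text{for all }\lambda\in I,\ n\ge2.
\]
\end{theorem}

\section{Organization of the Paper}

Section~\ref{sec:slabs} contains connectivity estimates in slabs orthogonal to $\ell$. Section~\ref{sec:shape} uses them to determine the probability and the shape of a long finite cluster. The walk enters in Section~\ref{sec:record}, where we control its environment at the times $T_n$. Section~\ref{sec:traps} combines these results to bound the time spent in traps. Theorem~\ref{thm:hitting} is proved in Section~\ref{sec:hitting}, and Theorems~\ref{thm:speed} and~\ref{thm:displacement} are deduced in Section~\ref{sec:speed}.

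\section{Connectivity in Slabs}\label{sec:slabs}

We write $|\cdot|$ for the Euclidean norm, $B(x,r)$ for the open Euclidean ball, and $y_\perp:=y-(y\cdot\ell)\ell$. The number $y\cdot\ell$ is the \emph{depth} of $y$. For $n\in\Z$, define the half-space and the \emph{layer}
\[
\HH_n:=\{y\in\Z^d:y\cdot\ell\ge n\},\qquad \LL_n:=\HH_n\setminus\HH_{n+1}.
\]
The endpoints of an edge lie in equal or consecutive layers. A \emph{slab} is a set $\HH_a\setminus\HH_b$, and its thickness is $b-a$. We regard $\HH_a$ as a slab of infinite thickness. Let $e_*$ be a signed coordinate vector that maximizes $e_*\cdot\ell$, so that $d^{-1/2}\le e_*\cdot\ell\le1$. A \emph{cluster of a set} is a connected component of the open subgraph induced on that set.

An \emph{$r$-cube} is a translate of $\{0,\dots,r\}^d$. It is \emph{good} if one of its clusters joins every pair of opposite faces and all its other clusters have diameter less than $r/4$ in the supremum norm. We call the first cluster the \emph{giant} of the cube. We use two standard consequences of the Grimmett--Marstrand theorem \cite{GM}. First, by \cite[Theorem 3.1]{Pi} (see also \cite[Section 7.4]{Gr}),
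\begin{equation}\label{eq:good}
\Pp(\text{a given $r$-cube is not good})\le Ce^{-cr}.
\end{equation}
Second, by \cite[Lemma 7.78]{Gr}, there is an integer $L$ such that, for all $n\ge1$,
\begin{equation}\label{eq:plate}
\Pp(x\leftrightarrow y\text{ in }\Pi)\ge c
\qquad\text{for all }x,y\in\Pi:=[0,L]\times[-n,n]^{d-1}.
\end{equation}

A \emph{chain} is a sequence of cubes of side at least $2$, in which each cube is obtained from the previous one by a unit translation or by enlarging it to a cube whose side is greater by one. The giants of two consecutive good cubes intersect. Thus all the giants along a chain of good cubes are connected.

Put $K_0:=10d$. Two $r$-cubes in a slab of thickness at least $2K_0r$ are linked by a chain of $r$-cubes in that slab, within a bounded distance of their convex hull. Indeed, one first moves both cubes away from the boundary by at most $d$ steps $\pm e_*$, and then follows a straight line as closely as the lattice allows.

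Cubes do not fit the boundary of a tilted slab, so paths near the boundary need a separate argument. Say that $x$ has an \emph{$r$-arm in $S$} if an open path in $S$ joins $x$ to a site $y$ with $|y-x|_\infty=r$. Let $\cU(S,x,r)$ be the event that either $x$ has no $r$-arm in $S$, or $x$ is joined in $S\cap B(x,K_0r)$ to an open path of diameter at least $r/4$ lying in some $r$-cube $\Lambda\subset S\cap B(x,K_0r)$. If $\Lambda$ is good, that path belongs to its giant. The event depends only on the edges of $S\cap B(x,K_0r)$.

\begin{lemma}[Arms near the boundary]\label{lem:boundary}
If $S$ is a slab of thickness at least $2K_0r$ and $x\in S$, then $\Pp(\cU(S,x,r)^c)\le Ce^{-cr}$.
\end{lemma}

\begin{proof}
We may take $r$ large. At most one boundary hyperplane of $S$ meets $B(x,K_0r)$. Replacing $\ell$ by $-\ell$ if necessary, we may assume that, within this ball, increasing the depth does not lead out of $S$. By a union bound and a relabelling of the coordinate directions, it suffices to consider arms inside $x+[-r,r]^d$ that end on the face $y_1=x_1+r$. We may assume that this face meets $S$.

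For $1\le k<r/(L+1)-1$, let
\[
\Sigma_k:=\{y:k(L+1)\le y_1-x_1\le k(L+1)+L\}.
\]
Reveal the edges having an endpoint with $y_1-x_1<k(L+1)$. If the arm exists, these edges join $x$, inside $S\cap(x+[-r,r]^d)$, to a site $z\in\Sigma_k$. We choose $z$ by a fixed rule.

There is a lattice segment of bounded length in $\Sigma_k\cap S$ from $z$ to a site $z'$ such that $z'_1=z_1$ and $z'+Le_1\in S$. If $\ell_j\ne0$ for some $j\ge2$, take $\lceil L/|\ell_j|\rceil$ steps in the direction $\operatorname{sgn}(\ell_j)e_j$. Otherwise $\ell=\pm e_1$ and $\Sigma_k\subset S$, and we take $z'=z$. Choose signs $\epsilon_j$ with $\epsilon_j\ell_j\ge0$. The plate
\[
z'+[0,L]\times\prod_{j\ge2}\epsilon_j[0,2\lfloor r/2\rfloor]
\]
lies in $\Sigma_k\cap S$. Extending it in the direction $\epsilon_1e_1$ gives an $r$-cube in $S\cap B(x,K_0r)$.

No edge of $\Sigma_k$ has been revealed. By \eqref{eq:plate} and the Harris inequality, with conditional probability at least $c$ the segment is open and $z'$ is joined within the plate to its opposite corner. This implies $\cU(S,x,r)$. The outcome is known once the edges for step $k+1$ are revealed. Hence the probability that the arm exists and all the attempts fail is at most $(1-c)^{r/(L+1)-2}$.
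\end{proof}

For $z\in\LL_i$ and $h\ge0$, let $\Gamma_h(z)$ be the cluster of $z$ in $\HH_i\setminus\HH_{i+h+1}$. Let $\Gamma_\infty(z)$ be its cluster in $\HH_i$. For a finite subgraph $\Gamma$, we write $|\Gamma|$ for its number of sites and define
\[
\sigma(\Gamma):=\sum_{j\in\Z}|\Gamma\cap\LL_j|^{1/2},
\qquad\text{so that}\qquad|\Gamma|\le\sigma(\Gamma)^2.
\]
The next lemma is a coarse-grained Peierls estimate of the kind introduced by Kesten and Zhang \cite{KZ}.

\begin{lemma}[Surface bound]\label{lem:surface}
There are $h_0\ge1$ and $c_0>0$ such that, for all integers $h\ge h_0$, all $z$ and all $u\ge0$,
\[
\Pp\bigl(|\Gamma_h(z)|<\infty,\ \sigma(\Gamma_h(z))\ge u\bigr)\le Ce^{-c_0u}.
\]
\end{lemma}

\begin{proof}
Let $r$ be a large integer, put $h_0:=2K_0r$, and let $S:=\HH_i\setminus\HH_{i+h+1}$. Cut $[i,i+h+1]$ at integer points into intervals with lengths in $[h_0,2h_0]$, and tile $\ell^\perp$ by cubes of side $h_0$. The products are closed \emph{cells} in $\R^d$, indexed by a graph $\{1,\dots,k\}\times\Z^{d-1}$. Each cell contains an $r$-cube in its interior.

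Call a cell good if, within distance $10dh_0$ of it, every $r$-cube in $S$ is good and $\cU(S,x,r)$ holds for every $x\in S$. By \eqref{eq:good} and Lemma~\ref{lem:boundary}, a cell is bad with probability at most $Ce^{-cr}$. The range of dependence, measured in cells, depends only on $d$.

Suppose that $\Gamma=\Gamma_h(z)$ is finite. We may assume that its diameter is at least $2r$, since otherwise $\sigma(\Gamma)$ is bounded. Then all its sites have $r$-arms in $S$. The set $\widehat\Gamma$ of cells that meet an edge of $\Gamma$, viewed as a closed segment, is finite and connected. Let $\partial$ be the set of cells adjacent to $\widehat\Gamma$ that are joined to infinity outside $\widehat\Gamma$. Two cells are $*$-adjacent if their indices are at distance one in the supremum norm. The cell graph has one end, and its cycle space is generated by unit squares. Hence $\partial$ is $*$-connected by \cite[Lemma 2]{Ti}.

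Every cell $Q\in\partial$ is bad. Otherwise a site of $\Gamma$ near $Q$ would be joined to the giant of a nearby cube, and then along a chain to the giant of a cube inside $Q$. This would contradict $Q\notin\widehat\Gamma$.

Suppose that a copy of $\Z^{d-1}$ in the cell graph contains $m$ cells of $\widehat\Gamma$. By the Loomis--Whitney inequality, these cells meet at least $m^{(d-2)/(d-1)}\ge m^{1/2}$ lines in some coordinate direction. Each such line contains a cell of $\partial$. Summing over the copies gives $|\partial|\ge c(r)\sigma(\Gamma)$.

Finally, $\partial$ meets two opposite half-lines starting at the cell of $z$. If $|\partial|=N$, it therefore lies within distance $N$ of that cell, and there are at most $C^N$ possibilities for it. The probability that $N$ given cells are bad is at most $(Ce^{-cr})^{cN}$. These constants do not depend on $r$. We fix $r$ so large that the product of the two bounds is at most $e^{-N}$, and sum over $N\ge c(r)u$.
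\end{proof}

\section{The Shape of Long Finite Clusters}\label{sec:shape}

Let $\Gamma\subset\HH_i$ be a finite connected subgraph with a root $z\in\LL_i$. Its \emph{height} is the largest $h$ such that $\Gamma$ meets $\LL_{i+h}$. Its \emph{aperture} $A(\Gamma)$ is the least integer $A\ge1$ such that, for all integers $j\ge A$,
\begin{equation}\label{eq:aperture}
\text{(a)}\quad\Gamma\setminus\HH_{i+j+1}\subset B(z,j^3),
\qquad\qquad
\text{(b)}\quad|\Gamma\cap\HH_{i+h-j}|\le j^3.
\end{equation}
Thus the aperture controls both ends of $\Gamma$, and $A(\Gamma)\le|\Gamma|$.

For $z\in\LL_i$, let $\cX_h(z)$ be the event that $\Gamma_h(z)$ is finite and meets $\LL_{i+h}$. Let $\cY_h\subset\cX_h(0)$ be the event that the cluster of the origin in $\Z^d$ is finite, lies in $\HH_0$, and has height $h$. Define
\[
a_h(u):=\sup_z\Pp\bigl(\cX_h(z),\ \sigma(\Gamma_h(z))\ge u\bigr),
\qquad a_h:=a_h(0),\qquad b_h:=\Pp(\cY_h),
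\]
and
\[
\zeta:=\liminf_{h\to\infty}\Bigl(-\frac1h\log a_h\Bigr).
\]
An isolated segment in the direction $e_*$ shows that $a_h\ge b_h\ge c^{h+1}$. Since $\sigma\ge h$ on $\cX_h(z)$, Lemma~\ref{lem:surface} gives $a_h\le Ce^{-c_0h}$. Hence $0<\zeta<\infty$.

\begin{proposition}[Probability and shape of a long cluster]\label{prop:shape}
For every $k\ge1$ there is $C_k$ such that, for all $z$ and $h\ge0$,
\begin{equation}\label{eq:shape-upper}
\mathbf E\bigl[A(\Gamma_\infty(z))^k;\ \Gamma_\infty(z)\text{ is finite of height }h\bigr]\le C_ke^{-\zeta h}.
\end{equation}
Moreover, there is $A_0$ such that, for all $h\ge0$,
\begin{equation}\label{eq:shape-lower}
\Pp\bigl(\cY_h,\ A(\Gamma_\infty(0))\le A_0\bigr)\ge ce^{-\zeta h}.
\end{equation}
\end{proposition}

We prepare the proof with two lemmas. Work on $\cX_h(z)$, write $\Gamma=\Gamma_h(z)$, and number the layers so that $z$ is in layer $0$. Let $n_j$ be the number of sites of $\Gamma$ in layer $j$. Put $K:=10(\zeta+1)/c_0$. An index $m\in\{0,\dots,h-1\}$ is \emph{thin} if
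\begin{equation}\label{eq:thin}
\sum_{j\in J}n_j^{1/2}\le K|J|\qquad\text{for every interval of integers }J\ni m.
\end{equation}
In that case the layers indexed by such an interval $J$ contain at most $K^2|J|^2$ sites of $\Gamma$.

An index that is not thin lies in an interval violating the inequality in \eqref{eq:thin}, and this interval contains no thin index. Every finite family of intervals has a subfamily with the same union that covers each point at most twice. Therefore
\begin{equation}\label{eq:cover}
\text{if $N$ indices are not thin, then}\quad\sum_jn_j^{1/2}\ge KN/2.
\end{equation}
If these $N$ indices all lie on one side of a thin index, the sum may be restricted to that side.

For $0\le m<h$, cut the slab into a first part, with layers $0,\dots,m$, and a second part, with layers $m+1,\dots,h$. Let $U:=\Gamma_m(z)$. Let $V\subset\Gamma$ be a cluster of the second part that meets layer $h$, chosen by a fixed rule. Then $U$ meets layer $m$ and $V$ meets layer $m+1$. Let $\Delta_m$ be the largest value of $|j-m|$ over the layers $j$ that contain a site of $\Gamma$ outside $U\cup V$. If there is no such site, let $\Delta_m:=0$.

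\begin{lemma}[Cutting at a thin layer]\label{lem:cut}
For $0\le m<h$ and $t,u,u'\ge0$,
\begin{multline*}
\Pp\bigl(\cX_h(z),\ m\text{ is thin},\ \Delta_m\ge t,\ \sigma(U)\ge u,\ \sigma(V)\ge u'\bigr)\\
\le Ce^{-ct}\,a_m(u)\,a_{h-m-1}(u').
\end{multline*}
\end{lemma}

\begin{proof}
Fix possible values $U,V$, and condition on the two independent events that they are clusters of the first and second parts. This prescribes the edges of the first part that touch $U$ and the edges of the second part that touch $V$. The other edges of the slab, which we call \emph{free}, remain independent with parameter $p$. Let $F_U$ be the set of sites of $U$ in layer $m$, and let $F_V$ be the set of sites of $V$ in layer $m+1$. We may assume that $|F_U|\le K^2$. Let $\mathcal A$ be the event that $\cX_h(z)$ holds, $m$ is thin, and the rule selects $V$.

An open edge from $U$ to a site outside $U$ must join layers $m$ and $m+1$, and the same holds for $V$. Hence, on $\mathcal A$, every site of $\Gamma$ outside $U\cup V$ is joined to $F_U\cup F_V$ by open free edges.

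For $k\ge1$, let $W_k$ be the union of layers $m-k,\dots,m+k$. Let $Z_k$ be the set of sites in layers $m\pm k$ that are joined to $F_U\cup F_V$ by open free edges inside $W_k$. On $\mathcal A\cap\{\Delta_m>k\}$, some free edge from $Z_k$ to the complement of $W_k$ is open. If $|Z_k|\le36K^2$, then, given the edges of $W_k$, all these edges are closed with probability at least $(1-p)^{72dK^2}$. On $\mathcal A$, for every integer $t\ge1$,
\[
\sum_{k=1}^t|Z_k|^{1/2}\le K(2t+1)\le3Kt,
\]
so $|Z_k|\le36K^2$ for at least half of the indices $k\le t$. Revealing $W_1,W_2,\dots$ in turn, we see that $\mathcal A\cap\{\Delta_m\ge t\}$ has conditional probability at most $Ce^{-ct}$.

Let $D$ be the distance between $F_U$ and $F_V$. On $\mathcal A$, a shortest path in $\Gamma$ from $U$ to $V$ runs from $F_U$ to $F_V$ and lies in $W_{\Delta_m+1}$. Thus $D\le K^2(2\Delta_m+3)^2$, and the last bound improves to $Ce^{-ct-c\sqrt D}$.

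Now $V$ is the cluster in the second part of a site $y\in F_V$ at distance $D$ from some $x\in F_U$. Consequently
\[
\sum_{V:\,\sigma(V)\ge u'}\Pp(V\text{ is a cluster of the second part})\,e^{-c\sqrt D}
\le a_{h-m-1}(u')\sum_{x\in F_U}\sum_{y\in\Z^d}e^{-c\sqrt{|x-y|}}.
\]
The double sum is bounded. Summing over $U$ gives the factor $a_m(u)$.
\end{proof}

Set $\alpha_h:=e^{\zeta h}a_h$, $\beta_h:=e^{\zeta h}b_h$ and $\bar\alpha_h:=\max_{k\le h}\alpha_k$. By the definition of $\zeta$,
\begin{equation}\label{eq:root}
\limsup_{h\to\infty}\alpha_h^{1/h}=1.
\end{equation}

\begin{lemma}[Tail of the aperture]\label{lem:aperture}
For all $z$, $h\ge h_0$ and $r\ge0$,
\[
\Pp\bigl(\cX_h(z),\ A(\Gamma_h(z))>r\bigr)\le Ce^{-cr}\,\bar\alpha_h\,e^{-\zeta h}.
\]
\end{lemma}

\begin{proof}
For bounded $r$ this follows from the definition of $\bar\alpha_h$. It is therefore enough to show that, for large $j$, each condition in \eqref{eq:aperture} fails on $\cX_h(z)$ with probability at most $Ce^{-cj}\bar\alpha_he^{-\zeta h}$. Either failure implies $|\Gamma|\ge j^3$.

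Suppose that (a) fails. Assume first that there is no thin index $m\ge2j$. If $h\le4j$, we use $\sigma(\Gamma)\ge j^{3/2}$. If $h>4j$, then $\sigma(\Gamma)\ge Kh/4$ by \eqref{eq:cover}. In both cases Lemma~\ref{lem:surface} bounds the probability by $Ce^{-j-\zeta h}$, which suffices because $\bar\alpha_h\ge a_0>0$.

Otherwise let $m$ be the least thin index with $m\ge2j$. We claim that
\begin{equation}\label{eq:alternative}
\Delta_m\ge m/10\qquad\text{or}\qquad\sigma(U)\ge Km/10.
\end{equation}
If $\Delta_m<m/10$, then every site of $\Gamma$ in a layer of index at most $9m/10$ belongs to $U$. In particular $U$ contains a site violating (a), so $j^3\le|U|\le K^2(m+1)^2$. As $j$ is large, this gives $m\ge4j$. The indices $2j,\dots,m-1$ are not thin. By \eqref{eq:cover} and \eqref{eq:thin},
\[
\sigma(U)\ge\frac{Km}4-K\Bigl(\frac m{10}+1\Bigr)\ge\frac{Km}{10},
\]
which proves \eqref{eq:alternative}. By Lemmas~\ref{lem:cut} and~\ref{lem:surface}, this case has probability at most
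\[
C\sum_{2j\le m<h}\bigl(e^{-cm}a_m+e^{-(\zeta+1)m}\bigr)a_{h-m-1}
\le C\bar\alpha_he^{-\zeta h}\sum_{m\ge2j}\bigl(e^{-cm}\alpha_m+e^{-m}\bigr).
\]
The last sum is exponentially small in $j$ by \eqref{eq:root}.

Suppose now that (b) fails. If there is no thin index $m\le h-2j$, we argue as in the first case above. Otherwise let $m$ be the largest such index and put $k:=h-m$. Then $j^3\le K^2(k+1)^2$, so $k\ge4j$, and the indices $m+1,\dots,h-2j$ are not thin. The same computation shows that $\Delta_m\ge k/10$ or $\sigma(V)\ge Kk/10$. The probability is at most
\[
C\sum_{2j\le k\le h}a_{h-k}\bigl(e^{-ck}a_{k-1}+e^{-(\zeta+1)k}\bigr)\le Ce^{-cj}\bar\alpha_he^{-\zeta h}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:shape}]
We first show that there is $c_1>0$ with
\begin{equation}\label{eq:super}
\beta_{m+n+5}\ge c_1\beta_m\beta_n,\qquad m,n\ge0.
\end{equation}
Take possible clusters $\Gamma$ and $\Gamma'$ for the events $\cY_m$ and $\cY_n$, and let $x$ be a deepest site of $\Gamma$. Join $\Gamma$ to $\Gamma'+x+ke_*$ by the segment from $x$ to $x+ke_*$, where $k$ is the least integer for which the result has height $m+n+5$. Then $3<ke_*\cdot\ell<6$. Only a bounded number of edges is affected. The probability that the cluster of the origin is the new graph is therefore at least $c$ times the product of the corresponding probabilities for $\Gamma$ and $\Gamma'$. The new graph meets $\LL_{m+1}$ only along the segment, so it determines the endpoints of the segment up to boundedly many choices. Thus the construction is boundedly many to one, and \eqref{eq:super} follows.

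Iterating \eqref{eq:super} gives $c_1\beta_{k(m+5)-5}\ge(c_1\beta_m)^k$. Since $\beta_h\le\alpha_h$, \eqref{eq:root} implies $\beta_m\le1/c_1$ for all $m$.

Next let $h\ge h_0$ and $r\ge1$. On $\cX_h(z)\cap\{A\le r\}$, the number of sites of $\Gamma_h(z)$ in its first and last layers is bounded in terms of $r$. With conditional probability at least $c(r)$, all edges from $\Gamma_h(z)$ to the outside of the slab are closed. In that case a site $y$ of least depth lies in $B(z,r^3)$, and the configuration translated by $-y$ belongs to $\cY_{h-1}\cup\cY_h$. Together with Lemma~\ref{lem:aperture}, this gives
\begin{equation}\label{eq:seal}
\alpha_h\le C(r)(\beta_{h-1}+\beta_h)+Ce^{-cr}\bar\alpha_h,\qquad h\ge h_0.
\end{equation}
For large $r$ we obtain $\bar\alpha_h\le C+\bar\alpha_h/2$. Hence $(\alpha_h)$ is bounded.

If $\Gamma_\infty(z)$ is finite of height $h\ge h_0$, then it equals $\Gamma_h(z)$ and $\cX_h(z)$ holds. So \eqref{eq:shape-upper} follows from Lemma~\ref{lem:aperture}. If $h<h_0$, then $\Gamma_\infty(z)=\Gamma_{h_0}(z)$, and \eqref{eq:shape-upper} follows from $A\le\sigma^2$ and Lemma~\ref{lem:surface}.

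We turn to the lower bound. By \eqref{eq:cover}, on $\cX_h(z)$ either $\sigma(\Gamma)\ge Kh/4$ or at least $h/2$ indices are thin. Lemmas~\ref{lem:surface} and~\ref{lem:cut} therefore give
\[
h\alpha_h\le C\sum_{m=0}^{h-1}\alpha_m\alpha_{h-1-m}+Che^{-h},\qquad h\ge1,
\]
where the values $h<h_0$ are covered by enlarging $C$. It follows that the polynomial $\Xi_N(s):=1+\sum_{h\le N}\alpha_hs^h$ satisfies $\Xi_N'\le C\Xi_N^2$ on $[0,2]$. Thus $1/\Xi_N$ is Lipschitz there, uniformly in $N$. By \eqref{eq:root}, $\Xi_N(s)\to\infty$ for each $s>1$. Hence
\[
1+\sum_{h\ge0}\alpha_hs^h\ge\frac c{1-s},\qquad0\le s<1.
\]
Take $s=1-R/N$. Since $(\alpha_h)$ is bounded, the terms with $h>N$ contribute at most $Ce^{-R}N/R$. Fixing $R$ large, we get $\sum_{h\le N}\alpha_h\ge cN$ for all large $N$. Summing \eqref{eq:seal}, with $r$ large, then gives $\sum_{h\le N}\beta_h\ge cN$ for all large $N$.

The sequence $(\beta_h)$ is positive and bounded. So, for a small $c_2>0$, the set $\{h\ge0:\beta_h\ge c_2\}$ contains $0$ and $1$ and has positive lower density. By Schnirelmann's theorem \cite[Chapter 7]{Na}, for such a set there is $k$ such that every integer $n\ge0$ is a sum of $k$ of its elements. Now \eqref{eq:super} gives $\beta_{n+5(k-1)}\ge c_1^{k-1}c_2^k$. Hence $b_h\ge ce^{-\zeta h}$ for all $h$. Together with \eqref{eq:shape-upper} and Markov's inequality, this proves \eqref{eq:shape-lower}.
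\end{proof}

\section{The Environment at Record Times}\label{sec:record}

We use the following facts about electrical networks \cite[Chapter 2]{LP}. Let $g(x,y)$ be the expected number of visits to $y$ by the walk started at $x$, divided by $\pi(y)$. Then $g(x,y)=g(y,x)\le g(x,x)$, and $g(x,x)$ is the effective resistance from $x$ to infinity. In particular, $g(x,x)$ is at most the sum of the resistances $1/\cc$ along any infinite self-avoiding open path from $x$. The same facts hold for the walk killed on leaving a finite set, with the complement of that set in place of infinity.

For an exponent $\gamma$ to be chosen and an integer $r\ge1$, let
\[
Q_r:=\{y\in\Z^d:|y\cdot\ell|<r,\ |y_\perp|<r^\gamma\}.
\]
The walk started at $w$ makes a \emph{bad exit} from $w+Q_r$ if it leaves this set and its first position $y$ outside satisfies $(y-w)\cdot\ell<r$. The following lemma is a version, uniform in the bias, of the exit estimate of Fribergh and Hammond \cite{FH14}. We prove it by Agmon's method of exponential weights \cite{Ag}.

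\begin{lemma}[Exit estimate]\label{lem:exit}
There are $\gamma\ge3$ and events $\cE_r$, determined by the edges of $\{|y\cdot\ell|<2r\}$, such that $\Pp(\cE_r^c)\le Ce^{-cr}$ and
\[
P_0^\omega(\text{bad exit from }Q_r)\le Ce^{-cr}\qquad\text{for all }\omega\in\cE_r,\ \lambda\in I.
\]
\end{lemma}

\begin{proof}
We may take $r$ large. Partition $\ell^\perp$ into cubes $q$ of side $r$, and call the sets $\{y:y_\perp\in q\}$ \emph{columns}. Put $k:=\lceil K_1\log r\rceil$. A column is good if all $k$-cubes in $\{|y\cdot\ell|<2r,\ \operatorname{dist}(y_\perp,q)<r\}$ are good. By \eqref{eq:good}, we can fix $K_1$ so that a column is bad with probability at most $1/r$. The range of dependence, measured in columns, is bounded.

Put $N:=\lfloor r^{\gamma-1}/(2d)\rfloor$, and let $\cE_r$ be the event that the following two properties hold.
\begin{itemize}
\item[(E1)] In every self-avoiding $*$-path of $N$ columns starting at the column of the origin, at least half of the columns are good.
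\item[(E2)] All $\lfloor r/(10d)\rfloor$-cubes in $B(0,2r)$ are good.
\end{itemize}
Counting paths shows that (E1) fails with probability at most $C^Nr^{-cN}$. With \eqref{eq:good}, this gives the bound on $\Pp(\cE_r^c)$.

Fix $\omega\in\cE_r$, and let $Z$ be the cluster of $0$ in $Q_r$. We may assume that an open edge leads from $Z$ out of $Q_r$, since otherwise there is no exit. Let $f(y)$ be the function $g(0,y)$ for the walk killed on leaving $Q_r$. It is supported on $Z$, and the walk exits through an edge $(y,y')$ with probability $\cc(y,y')f(y)$.

By (E2), the origin belongs to the giant of a cube centred next to it. A chain in the direction $\ell$ then provides an open path from $0$ to the complement of $Q_r$, inside $B(0,2r)$ and at depth at least $-r/4$. Therefore
\begin{equation}\label{eq:f0}
\max f=f(0)\le Cr^de^{\lambda r/2}.
\end{equation}
Exit edges with $y'\cdot\ell\le-r$ have conductance at most $Ce^{-2\lambda r}$, and their number is polynomial in $r$. The probability of using one of them is thus at most $Ce^{-cr}$.

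It remains to treat lateral exits. Write
\[
\cD(u,u'):=\sum_{\{x,y\}}\cc(x,y)(u(x)-u(y))(u'(x)-u'(y)),\qquad\cD(u):=\cD(u,u).
\]
Let $Z'$ be the set of sites of $Z$ in or adjacent to a good column. For $y\in Z'$, a chain of $k$-cubes provides an open path from $y$ to the complement of $Q_r$, inside $B(y,3r)$ and at depth at least $y\cdot\ell-Ck$. Its resistance is at most $Cr^de^{Ck}/\pi(y)$. Each edge lies on at most $Cr^d$ of these paths. The Cauchy--Schwarz inequality along the paths gives
\begin{equation}\label{eq:hardy}
\sum_{y\in Z'}\pi(y)u(y)^2\le r^b\,\cD(u)\qquad\text{for all $u$ supported on }Z,
\end{equation}
where $b>0$ depends neither on $\gamma$ nor on $\lambda\in I$. We choose $\gamma:=3+b/2$.

For $y\in Z$, let $\phi(y)$ be the minimum, over paths in $Z$ from $0$ to $y$, of the number of edges having an endpoint in a good column. Put $\theta:=r^{-b/2}/2$ and $\psi:=e^{\theta\phi}$, and extend $\psi$ by $1$ outside $Z$. Along an edge of $Z$ the function $\phi$ changes by at most one, and it changes only if both endpoints are in $Z'$. Also $\cD(f,u)=u(0)$ for every $u$ supported on $Z$. Expanding the squares and using $4\sinh^2(\theta/2)\le2\theta^2$, we obtain
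\begin{align*}
\cD(\psi f)&=\cD(f,\psi^2f)+\sum_{\{x,y\}}\cc(x,y)f(x)f(y)(\psi(x)-\psi(y))^2\\
&\le f(0)+\theta^2\sum_{y\in Z'}\pi(y)\psi(y)^2f(y)^2.
\end{align*}
By \eqref{eq:hardy}, it follows that $\cD(\psi f)\le2f(0)$.

Let $(y,y')$ be an exit edge with $y\in Z$ and $|y'_\perp|\ge r^\gamma$. By (E1), every path from $0$ to $y$ visits at least $N/2$ good columns, so $\phi(y)\ge N/4$. Since $\cc(y,y')\psi(y)^2f(y)^2\le\cD(\psi f)$, \eqref{eq:f0} gives
\[
\cc(y,y')f(y)\le\bigl(2\cc(y,y')f(0)\bigr)^{1/2}e^{-\theta N/4}\le e^{Cr-cr^2}.
\]
Summing over the exit edges completes the proof.
\end{proof}

Put $\kappa:=\gamma+1\ge4$. A site $w\in\LL_n$ is \emph{$r$-regular} if the following three properties hold.
\begin{itemize}
\item[(R1)] The translate of $\cE_r$ to $w$ occurs.
\item[(R2)] All $r$-cubes in $\HH_{n-r}\cap B(w,r^{\kappa+2})$ are good.
\item[(R3)] The event $\cU(\HH_n,y,r)$ occurs for all $y\in\HH_n\cap B(w,r^{\kappa+2})$.
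\end{itemize}
This event depends only on the edges of $\HH_{n-2r}$, and it fails with probability at most $Ce^{-cr}$. Let $\rho(w)$ be the least integer $\rho\ge1$ such that $w$ is $r$-regular for all $r\ge\rho$.

For $n\ge0$, let $\mathcal F_n$ be generated by the edges not contained in $\HH_n$ and by the walk stopped at $T_n$. The steps taken before $T_n$ involve only those edges. Hence, under $\Prob_\lambda$, the edges of $\HH_n$ are independent of $\mathcal F_n$.

\begin{lemma}[Regularity at record times]\label{lem:record}
For all $\lambda\in I$ and all integers $n\ge0$, $r\ge1$,
\begin{gather}
\Prob_\lambda\bigl(T_n<\infty,\ \rho(X_{T_n})>r\bigr)\le Ce^{-cr},\label{eq:rho}\\
\Prob_\lambda\bigl(X_t\notin\HH_n\text{ for some }t\ge T_{n+r}\bigr)\le Ce^{-cr}.\label{eq:backtrack}
\end{gather}
\end{lemma}

\begin{proof}
Let $q_n(r)$ be the probability that $T_n<\infty$ and $X_{T_n}$ is not $r$-regular. Since $X_{T_0}=0$, we have $q_0(r)\le Ce^{-cr}$. For $n\ge1$, put $m:=(n-2r)_+$. If $X_{T_m}$ is $2r$-regular, then the walk after $T_m$ makes a bad exit from $X_{T_m}+Q_{2r}$ with quenched probability at most $Ce^{-cr}$. If there is no bad exit and $T_n<\infty$, then $|X_{T_n}-X_{T_m}|\le Cr^\gamma$.

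The $r$-regularity of a given site of $\LL_n$ is independent of $(T_m,X_{T_m})$. Indeed, either $m=n-2r$, or $m=0$ and this pair is deterministic. A union bound over the possible values of $X_{T_n}$ now gives
\[
q_n(r)\le q_m(2r)+Ce^{-cr}.
\]
We iterate this until level $0$ is reached, and obtain $q_n(r)\le C\sum_{k\ge0}e^{-c2^kr}$. Summing over the scales proves \eqref{eq:rho}.

Suppose that $X_t\notin\HH_n$ at a time $t$ with $T_i\le t<T_{i+1}$, where $i\ge n+r$. Then the walk after $T_i$ makes a bad exit from $X_{T_i}+Q_{i-n}$. This has probability at most $q_i(i-n)+Ce^{-c(i-n)}$. Summing over $i$ proves \eqref{eq:backtrack}.
\end{proof}

\section{Time Spent in Traps}\label{sec:traps}

An \emph{$n$-trap} is either a finite cluster of $\HH_{n+1}$ or a single site of $\LL_n$, which in both cases is required to be joined to infinity by an open path in $\HH_n$. A trap of the first kind meets $\LL_{n+1}$, and any of its sites in that layer may serve as its root. A trap of the second kind is its own root, and has height $0$ and aperture $1$. If $y$ is joined to infinity in $\HH_0$, then $y$ belongs to an $n$-trap with $0\le n\le y\cdot\ell$. To see this, take the largest $n$ such that $y$ is joined to infinity in $\HH_n$.

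The next lemma is deterministic, and its bounds do not involve the height of the trap.

\begin{lemma}[A trap inserted into a regular environment]\label{lem:obstacle}
Let $w\in\LL_n$, and suppose that $\rho=\rho(w)$ is finite in $\omega$. Let $\Gamma$ be an $n$-trap of another configuration $\omega'$, with root $z$ and aperture $A$. Assume that $\omega'$ agrees with $\omega$ on all edges having no endpoint in $\Gamma$. Write $g'$ for the function $g$ in $\omega'$, and put $D:=|z-w|$. Then
\begin{equation}\label{eq:resistance}
g'(x,x)\le C(\rho+A+D)^Ce^{-2\lambda n}\qquad\text{for all }x\in\Gamma.
\end{equation}
Moreover, there is $C_1$ such that, if $D\ge C_1(\rho+A)^\kappa$, then
\begin{equation}\label{eq:find}
P_w^{\omega'}(X\text{ visits }\Gamma)\le C\exp(-cD^{1/\kappa}).
\end{equation}
\end{lemma}

\begin{proof}
Write $\dd(y):=y\cdot\ell-n$ and $\tr(y):=|(y-z)_\perp|$. By \eqref{eq:aperture}(a), for every real $j\ge A$,
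\begin{equation}\label{eq:funnel}
y\in\Gamma,\quad\dd(y)\le j\qquad\Longrightarrow\qquad\tr(y)\le j^3.
\end{equation}
Let $s_0$ be a large constant. We first prove an estimate for sites at a safe distance from $\Gamma$. Let $s\ge\max(\rho,A,s_0)$ be an integer with $D\le s^{\kappa+1}$. Suppose that $y$ has an $s$-arm in $\HH_n$ for $\omega'$, and that
\begin{equation}\label{eq:outer}
0\le\dd(y)\le3K_0s,\qquad\tfrac12s^\kappa\le\tr(y)\le s^{\kappa+1}.
\end{equation}
We claim that
\begin{equation}\label{eq:escape}
g'(y,y)\le Cs^Ce^{-2\lambda(n+m)},\qquad\text{where }m:=(\dd(y)-K_0s)_+.
\end{equation}

Since $\kappa\ge4$, \eqref{eq:funnel} shows that $B(y,K_0s)$ does not meet $\Gamma$. The two configurations therefore agree in this ball, which is contained in $B(w,s^{\kappa+2})$. By (R3) and (R2), $y$ is joined within $\HH_n\cap B(y,K_0s)$ to the giant of an $s$-cube in this set. The resistance of this connection is at most $Cs^de^{-2\lambda(n+m)}$.

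Let $\xi$ be the centre of that cube, and let $\mathbf n$ be the unit vector in the direction of $(\xi-z)_\perp$. Starting from this cube, form an infinite chain whose centres follow, within a bounded distance, the curve
\[
\xi+u\ell+\bigl((s+u)^\kappa-s^\kappa\bigr)\mathbf n,\qquad u\ge0,
\]
and whose side at parameter $u$ is $s+\lfloor u/d\rfloor$. Every site $y'$ of a cube at parameter $u$ satisfies
\[
m+\tfrac u2-C\le\dd(y')\le C(s+u),\qquad
\tr(y')\ge\tfrac13(s+u)^\kappa,\qquad
|y'-w|\le C(s+u)^{\kappa+1}.
\]
For $s_0$ large, all these cubes avoid $\Gamma$ by \eqref{eq:funnel}, and they are good by (R2). Their giants thus form an infinite connected graph that is open in $\omega'$. The cubes with $u\in[j,j+1]$ contain at most $C(s+j)^C$ edges in total, and each open one has resistance at most $Ce^{-2\lambda(n+m)-\lambda j}$. Summing over $j\ge0$ proves \eqref{eq:escape}.

To prove \eqref{eq:resistance}, put $r:=\lceil\max(\rho,A,D,s_0)\rceil$ and
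\[
s(y):=r+\Bigl\lfloor\frac{\dd(y)}{2K_0}\Bigr\rfloor,\qquad
\mathcal N:=\{y\in\HH_n:\tr(y)<s(y)^\kappa\}.
\]
Since $\dd(y)\le2K_0s(y)$, \eqref{eq:funnel} gives $\Gamma\subset\mathcal N$. The sum of the resistances of all open edges touching $\mathcal N$ is at most $Cr^Ce^{-2\lambda n}$. Follow an infinite self-avoiding $\omega'$-open path in $\HH_n$ from $x\in\Gamma$. If it stays in $\mathcal N$, we are done. Otherwise let $y$ be its first site outside $\mathcal N$, and put $s:=s(y)$. Then $s^\kappa\le\tr(y)\le(s+1)^\kappa+1$, so \eqref{eq:outer} holds. The rest of the path supplies the arm. In \eqref{eq:escape} we have $m\ge K_0(s-2r)_+$, and hence
\[
g'(y,y)\le Cs^Ce^{-2\lambda K_0(s-2r)_+}e^{-2\lambda n}\le Cr^Ce^{-2\lambda n}.
\]
Adding the resistance of the path from $x$ to $y$ proves \eqref{eq:resistance}.

To prove \eqref{eq:find}, put $s:=\lfloor D^{1/\kappa}\rfloor$. For $C_1$ large, $s\ge\max(\rho,A,s_0)$. Since $\kappa>\gamma$, the box $w+Q_{2K_0s}$ and its outer boundary lie in
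\[
\{y:\dd(y)\le3K_0s,\ s^\kappa/2\le\tr(y)\le s^{\kappa+1}\}.
\]
They therefore avoid $\Gamma$, and the exit law of the box is the same in $\omega$ and $\omega'$. By (R1), a bad exit has probability at most $Ce^{-cs}$. Any other exit point $y$ has $\dd(y)\ge2K_0s$, and the reversed trajectory gives it an $s$-arm in $\HH_n$. Thus \eqref{eq:escape} applies with $m\ge K_0s$.

The walk can enter $\Gamma$ only in the layer of the root, which contains at most $CA^{3d}$ sites $x$ of $\Gamma$. Starting from $y$, it visits such a site with probability at most
\[
\pi(x)g'(y,x)\le\pi(x)g'(y,y)\le Cs^Ce^{-2\lambda K_0s}.
\]
Since $A\le s$, this proves \eqref{eq:find}.
\end{proof}

Let $\tau_{n,h}$ be the total time that the walk spends in $n$-traps of height $h$.

\begin{proposition}[Occupation of traps]\label{prop:occupation}
For all $n,h\ge0$ and $\lambda\in I$,
\[
\Prob_\lambda(\tau_{n,h}>0)\le Ce^{-\zeta h},
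\qquad
\E_\lambda[\tau_{n,h}]\le Ce^{(2\lambda-\zeta)h}.
\]
\end{proposition}

\begin{proof}
In the setting of Lemma~\ref{lem:obstacle}, \eqref{eq:find} implies that, for every $k\ge1$ and every value of $D$,
\begin{equation}\label{eq:find2}
P_w^{\omega'}(X\text{ visits }\Gamma)\le C_k(\rho A)^{\kappa k}(1+D)^{-k}.
\end{equation}
After the first visit, the expected time in $\Gamma$ is at most $\sum_{x\in\Gamma}\pi(x)g'(x,x)$. If $\Gamma$ has height $h$, then \eqref{eq:aperture}(b) gives
\[
\sum_{x\in\Gamma}\pi(x)\le Ce^{2\lambda(n+h)}\sum_{j\ge0}(A+j)^3e^{-2\lambda j}\le CA^3e^{2\lambda(n+h)}.
\]
Combining this with \eqref{eq:resistance} and with \eqref{eq:find2} for a large $k$, we get
\begin{equation}\label{eq:time}
E_w^{\omega'}[\text{time spent in }\Gamma]\le C(\rho A)^C(1+D)^{-d-1}e^{2\lambda h}.
\end{equation}

Now fix $z\in\LL_{n+1}$ and a possible finite value $\Gamma$ of $\Gamma_\infty(z)$ with height $h$. The event $\{\Gamma_\infty(z)=\Gamma\}$ prescribes the edges of $\HH_{n+1}$ that touch $\Gamma$. Let $\omega^\Gamma$ be obtained from $\omega$ by imposing these states. Under $\Pp$, the configuration $\omega^\Gamma$ has the conditional law given this event. Moreover, the walk stopped at $T_n$ has the same law in $\omega^\Gamma$ as in $\omega$, and it visits no $n$-trap before $T_n$.

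Whenever $\Gamma$ is an $n$-trap of $\omega^\Gamma$, we apply \eqref{eq:time} with $\omega'=\omega^\Gamma$ and $w=X_{T_n}$. The radius $\rho$ is evaluated in the unconditioned configuration $\omega$. Summing over $z$ and $\Gamma$, we find that traps of the first kind contribute to $\E_\lambda[\tau_{n,h}]$ at most
\[
Ce^{2\lambda h}\,\E_\lambda\Biggl[\mathbf 1_{\{T_n<\infty\}}\sum_{z\in\LL_{n+1}}\frac{\rho(X_{T_n})^C}{(1+|z-X_{T_n}|)^{d+1}}\sum_\Gamma\Pp(\Gamma_\infty(z)=\Gamma)A(\Gamma)^C\Biggr].
\]
By \eqref{eq:shape-upper} and \eqref{eq:rho}, this is at most $Ce^{(2\lambda-\zeta)h}$. Traps of the second kind occur only for $h=0$. For them we apply \eqref{eq:time} with $\omega'=\omega$ and sum over $z\in\LL_n$. This proves the second bound. The first follows from the same summation, using \eqref{eq:find2} with $k=d+1$ in place of \eqref{eq:time}.
\end{proof}

\section{Hitting Times}\label{sec:hitting}

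Put $\delta:=2\lambda-\zeta$ and
\begin{equation}\label{eq:Theta}
\Theta(H):=\int_0^He^{\delta h}\,dh\asymp e^{\delta_+H}\min(H,1/|\delta|).
\end{equation}
Let $H$ be bounded away from zero. Then, uniformly in $\lambda\in I$, we have $\Theta(H)\asymp\sum_{0\le h\le H}e^{\delta h}$, and $\Theta(H+R)\le C(R)\Theta(H)$ for each fixed $R>0$.

\begin{proof}[Proof of Theorem~\ref{thm:hitting}]
Write $H_n:=\zeta^{-1}\log n$. We first prove the theorem with $\Theta(H_n)$ in place of $\Psi_\lambda(n)$, and identify $\zeta$ at the end. We use throughout that $\Prob^*_\lambda\le C\,\Prob_\lambda$.

\emph{Upper bound.} Let $r$ be large and fixed. By \eqref{eq:backtrack} and Lemma~\ref{lem:exit}, outside an event of probability $Ce^{-cr}$ the walk stays in $\HH_0$ after $T_r$ and makes no bad exit from $Q_r$. In that case $T_r$ is at most the exit time of $Q_r$. When the cluster of the origin is infinite, this exit time has quenched mean at most $C(r)$, because $Q_r$ is finite and transition probabilities along open edges are bounded below.

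Under $\Prob^*_\lambda$ the trajectory is unbounded. If it stays in $\HH_0$ after $T_r$, then every site visited from that time on is joined to infinity in $\HH_0$. Hence
\[
T_n\le T_r+\sum_{j=0}^{n-1}\sum_{h\ge0}\tau_{j,h}.
\]
By Proposition~\ref{prop:occupation}, the terms with $h>H_n+R$ all vanish outside an event of probability at most $Cne^{-\zeta(H_n+R)}=Ce^{-\zeta R}$. The other terms have total mean at most $C(R)\,n\Theta(H_n)$. Also $n\Theta(H_n)\ge c$ for $n\ge2$. Taking $r$ and $R$ large and applying Markov's inequality gives the upper bound, uniformly in $\lambda$ and $n$.

\emph{Lower bound.} We offer the walk a trap at a sequence of random levels $0=m_0<m_1<\cdots$. Put $q:=\lceil3\sqrt d\,\rceil$, and suppose that $m_k=m$. If $T_m=\infty$, set $m_{k+1}:=m+1$. Otherwise let
\[
z:=X_{T_m}+qe_*,\qquad e:=\{z-e_*,z\},
\]
and let $\omega_e$ be $\omega$ with the edge $e$ closed. Let $J$ be the least $j\ge0$ such that $\omega_e\notin\cX_j(z)$, and set $m_{k+1}:=m+q+J+2$.

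The value of $J$ is determined by edges in layers of index at most $m+q+J$. Thus each $m_k$ is a stopping time of $(\mathcal F_m)$, and given $\mathcal F_{m_k}$ the edges of $\HH_{m_k}$ are independent with parameter $p$. The conditional probability that $J>j$ is at most $a_j/(1-p)$. Therefore
\begin{equation}\label{eq:levels}
\E_\lambda[m_k]\le Ck.
\end{equation}

Let $H\ge1$ be an integer, and define the $\mathcal F_{m_{k+1}}$-measurable variables
\[
Y_k:=\min\bigl(T_{m_{k+1}}-T_{m_k},\,e^{2\lambda H}\bigr),
\]
with $Y_k:=e^{2\lambda H}$ if $T_{m_k}=\infty$. We claim that, for a small $c_3>0$,
\begin{equation}\label{eq:mean}
\E_\lambda[Y_k\mid\mathcal F_{m_k}]\ge\mu:=c_3\sum_{h=0}^He^{\delta h}.
\end{equation}
On $\{T_{m_k}=\infty\}$ this holds because $\sum_he^{-\zeta h}<\infty$. Suppose that $T_{m_k}<\infty$. For $0\le h\le H$, consider the event that the segment from $X_{T_{m_k}}$ to $z$ is open and that $\omega_e$, translated by $-z$, lies in $\cY_h\cap\{A\le A_0\}$. These events are disjoint and depend only on the edges of $\HH_{m_k}$. The two requirements involve different edges, so by \eqref{eq:shape-lower} the conditional probability is at least $ce^{-\zeta h}$.

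On this event, the cluster $\Gamma$ of $z$ in $\omega_e$ is attached to the rest of $\omega$ only by $e$. By the definition of $J$, it does not meet $\HH_{m_{k+1}}$. Let $x$ be a deepest site of $\Gamma$, and let $\mathcal R$ be the effective resistance between $x$ and $z-e_*$. By \eqref{eq:aperture}(a), the sum of all the resistances in $\Gamma$ is at most $C/\cc(e)$. Hence
\[
1/\cc(e)\le\mathcal R\le C/\cc(e).
\]
The walk follows the segment to $z$ with probability at least $c$. It then reaches $x$ before $z-e_*$ with probability $1/(\cc(e)\mathcal R)\ge c$. After that, the number of visits to $x$ before leaving $\Gamma$ is geometric, with parameter $1/(\pi(x)\mathcal R)\le Ce^{-2\lambda h}$. So $Y_k\ge ce^{2\lambda h}$ with quenched probability at least $c$. Summing over $h$ proves \eqref{eq:mean}.

We apply the inequality $e^{-y}\le1-(1-e^{-1})y$, valid for $0\le y\le1$, to $y=e^{-2\lambda H}Y_k$. By \eqref{eq:mean}, successive conditioning and Markov's inequality,
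\begin{equation}\label{eq:chernoff}
\Prob_\lambda\Bigl(\sum_{k<N}Y_k\le\frac{N\mu}2\Bigr)
\le\exp\Bigl(-\frac{N\mu}{8e^{2\lambda H}}\Bigr)\le\exp\bigl(-cNe^{-\zeta H}\bigr).
\end{equation}
Let $\epsilon>0$ be small and $n\ge2\epsilon^{-2}$. Take $N:=\lceil\epsilon n\rceil$ and $H:=\lceil\zeta^{-1}\log(\epsilon^2n)\rceil$. By \eqref{eq:levels} and \eqref{eq:chernoff}, outside an event of $\Prob^*_\lambda$-probability $C\epsilon+Ce^{-c/\epsilon}$ we have $m_N\le n$ and
\[
T_n\ge\sum_{k<N}Y_k\ge\frac{N\mu}2\ge c(\epsilon)\,n\Theta(H_n).
\]
For $2\le n<2\epsilon^{-2}$, the same bound follows from $T_n\ge n$.

\emph{Identification of $\zeta$.} The two bounds hold for every compact interval $I$. The sequence $\Theta(H_n)$ is bounded if $2\lambda<\zeta$, and tends to infinity otherwise. By \eqref{eq:lln}, $v(\lambda)>0$ exactly when $2\lambda<\zeta$. Thus $\zeta=2\lambda_c$. Comparing with \eqref{eq:Psi}, we find $\Psi_\lambda(n)=2\Theta(H_n)$, which completes the proof.
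\end{proof}

\section{Speed and Displacement}\label{sec:speed}

The uniformity in Theorem~\ref{thm:hitting} allows us to let $n\to\infty$ without losing control of the constants.

\begin{proof}[Proof of Theorem~\ref{thm:speed}]
Let $M$ be given by Theorem~\ref{thm:hitting} for $\varepsilon=1/2$, and fix $\lambda\in I$. If $\lambda<\lambda_c$, then $\Psi_\lambda(n)\to1/(\lambda_c-\lambda)$. Since the limit in \eqref{eq:lln} is deterministic,
\[
\frac1{M(\lambda_c-\lambda)}\le\frac1{v(\lambda)}\le\frac M{\lambda_c-\lambda}.
\]
If $\lambda\ge\lambda_c$, then $\Psi_\lambda(n)\to\infty$, and hence $v(\lambda)=0$.
\end{proof}

It remains to invert the relation between time and distance.

\begin{proof}[Proof of Theorem~\ref{thm:displacement}]
Let $t$ be large, and put
\[
H:=\frac{\log t}{2\lambda},\qquad\nu:=\frac t{\Theta(H)},\qquad H':=\frac{\log\nu}\zeta.
\]
Since $\delta=2\lambda\eta$, we have $\nu=2\lambda t\,\Phi_\lambda(t)$. We claim that $H'\asymp H$ and $\Theta(H')\asymp\Theta(H)$, uniformly in $\lambda\in I$.

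If $\delta\le0$, then $c\le\Theta(H)\le H$. So $H'\asymp H$, and the claim follows from \eqref{eq:Theta}. If $\delta>0$, then \eqref{eq:Theta} gives
\[
H'=H-\zeta^{-1}\log\min(H,1/\delta)+O(1).
\]
Thus $H'\asymp H$ and $\delta|H-H'|\le C$, and the claim again follows from \eqref{eq:Theta}.

It follows that $\nu\to\infty$ uniformly as $t\to\infty$, and that $\nu\Psi_\lambda(\nu)=2\nu\Theta(H')\asymp t$. For $R>1$, set $n_-:=\lfloor\nu/R\rfloor$ and $n_+:=\lceil R\nu\rceil$. Since $\Psi_\lambda$ is increasing,
\[
n_-\Psi_\lambda(n_-)\le Ct/R,\qquad n_+\Psi_\lambda(n_+)\ge cRt.
\]
By Theorem~\ref{thm:hitting}, we can fix $R$ so that, for all large $t$ and all $\lambda\in I$,
\[
\Prob^*_\lambda\bigl(T_{n_-}\le t<T_{n_+}\bigr)\ge1-\varepsilon/2.
\]
On this event $X_t\cdot\ell<n_+$. By \eqref{eq:backtrack}, we also have $X_t\cdot\ell\ge\lfloor n_-/2\rfloor$, outside a further event of probability at most $Ce^{-cn_-}$. This probability is less than $\varepsilon/2$ for large $t$, which proves the theorem.
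\end{proof}

\end{document}
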